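\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{poc}{\begin{proof}[Proof of claim]}{\end{proof}}
\setlist[enumerate]{label=\textup{(\roman*)}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\Err}{\mathrm{Err}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

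\title{\LARGE Regular graphs with large Cheeger constant are Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How much edge expansion forces a Hamilton cycle in a regular graph? Brada\v{c} and Janzer proved that an $n$-vertex $d$-regular $\gamma$-edge-expander is Hamiltonian if $d\ge(\gamma^{-1}\log n)^{O(1)}$ and the graph is either bipartite or far from bipartite. In the other direction, Chen, Liu, Wei and Yang constructed examples with $d=\Theta(\gamma^{-1})$ and circumference $O(\gamma n)$. We show that their construction lies at the threshold: for an absolute constant $C$, every $d$-regular $\gamma$-edge-expander with $d\ge C\gamma^{-1}$ is Hamiltonian. Equivalently, every regular graph with a sufficiently large Cheeger constant is Hamiltonian, whatever its order and degree. In particular, an additive spectral gap $d-\lambda_2\ge 2C$ suffices.

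The main ingredient is an absorber that closes linearly many paths into one cycle, however their ends are paired. We find it in every nearly regular bipartite sublinear expander of large constant degree. The solution of the Kadison--Singer problem lets us place such absorbers without exhausting any cut.
\end{abstract}

\section{Introduction}
A central aim in the study of Hamilton cycles is to replace the density in Dirac's theorem \cite{Dirac} by a condition that sparse graphs can satisfy. Expansion is the natural candidate. Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov \cite{DMMPS} confirmed a conjecture of Krivelevich and Sudakov \cite{KrS} by showing that a $d$-regular graph is Hamiltonian when all its nontrivial eigenvalues have absolute value at most a small constant times $d$.

For the much weaker expansion introduced by Koml\'os and Szemer\'edi \cite{KS}, the picture is less clear. Letzter, Methuku and Sudakov \cite{LMS} found nearly spanning cycles in regular sublinear expanders of polylogarithmic degree. Montgomery \cite{Mont} conjectured that large constant degree gives a Hamilton cycle. His conjecture concerns vertex expansion, and it was disproved by Chen, Liu, Wei and Yang \cite{CLWY}. Li and Tang \cite{LT} then showed that even a fixed positive rate of vertex expansion does not suffice, however large the degree. This leaves edge expansion. We write $\overline X=V(G)\setminus X$.

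\begin{definition}[\cite{BJ}]
An $n$-vertex $d$-regular graph $G$ is a \emph{$\gamma$-edge-expander} if $e(X,\overline X)\ge\gamma d|X|$ whenever $|X|\le2n/3$.
\end{definition}

The \emph{Cheeger constant} $h(G)$ is the minimum of $e(X,\overline X)/|X|$ over $1\le|X|\le n/2$. Thus a $\gamma$-edge-expander has $h(G)\ge\gamma d$.

\subsection{The threshold for edge expanders}
Brada\v{c} and Janzer \cite{BJ} proved Hamiltonicity for large bipartite $\gamma$-edge-expanders with $d>(\gamma^{-1}\log n)^{10^8}$, and a similar statement for graphs that are far from bipartite; see also M\"uyesser \cite{Muy}. A result of Li and Tang \cite{LT} gives a cycle of length $(1-\eta)n$ once $\gamma d$ is large in terms of $\eta$. On the other hand, the dense--lobe construction \cite[Theorem~1.7]{CLWY} has $\gamma d\ge1/64$ and circumference at most $64\gamma n$. We prove that a larger constant in place of $1/64$ already forces a Hamilton cycle.

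\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that every regular graph $G$ with $h(G)\ge C$ is Hamiltonian. In particular, every $d$-regular $\gamma$-edge-expander with $d\ge C/\gamma$ is Hamiltonian.
\end{theorem}

The condition is best possible up to the value of $C$. It does not involve $n$, and it allows graphs that are close to bipartite. Theorem~\ref{thm:main} also applies to spectral expanders and to the two robust notions of expansion compared in \cite[Definitions~1.2 and~1.3]{CLWY}.

\begin{corollary}\label{cor:main}
An $n$-vertex $d$-regular graph $G$ is Hamiltonian in each of the following cases.
\begin{enumerate}
\item Its second largest eigenvalue is at most $d-2C$.
\item It is a weak $(\eps,c,s)$-robust expander with $\eps>0$ and $s\ge C$.
\item It is an $(\eps_1,k)$-robust expander with $\eps_1\le1$, $k\le d$ and $d\ge2C\eps_1^{-1}\log^2\frac{15n}{2k}$.
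\end{enumerate}
\end{corollary}

\subsection{Absorbers with linearly many ports}
We use the absorption method of R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS}. When $d$ is bounded, a cycle factor may have linearly many cycles, while every cycle of $G$ may have logarithmic length. There is then no room to give each cycle its own absorbing gadget.

\begin{definition}
An \emph{absorber} is a graph $A$ with a nonempty set $\Pi\subseteq V(A)$ of \emph{ports}, of even size, such that for every perfect matching $\pi$ of new edges on $\Pi$, the multigraph $A+\pi$ has a Hamilton cycle containing $\pi$.
\end{definition}

\begin{theorem}\label{thm:absorber}
For every $K\ge1$ there are $\beta>0$, $t$ and $\Delta_0$ with the following property. Let $\Delta\ge\Delta_0$, and let $J$ be a bipartite graph with at least one edge and maximum degree at most $\Delta$, in which
\begin{equation}\label{eq:profile}
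e(S,\overline S)\ge\frac{\Delta|S|}{K\log^2(3|S|)}\qquad(1\le|S|\le|V(J)|/2).
\end{equation}
Let $P$ be the transition matrix of the lazy walk that takes each incident edge with probability $1/(2\Delta)$. Then $J$ contains an absorber whose ports satisfy $P^t(v,\Pi)\ge\beta$ for every $v\in V(J)$.
\end{theorem}

We start with a sparse absorber and repeatedly increase the density of its ports. The choices needed to avoid closing a cycle too early are made at \emph{gates}. All gates of a stage share one subdivided regular graph, whose perfect matchings compensate for these choices. We call this the \emph{spider--gate construction}.

Under the hypothesis of Theorem~\ref{thm:main}, a set of about $d$ vertices may be cut off by $O(C)$ vertices. Everything we set aside must therefore use only a small fraction of every cut. The second ingredient, the \emph{bar--connector construction}, gives subcubic networks that have this property and still cross every cut in proportion to its size. They join the absorbers to one another and to the cycles that cover the rest of $G$.

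Several tools come from earlier work. Switches built on even cycles appear in the sorting networks of \cite{HMMP}, and random walks are used to connect vertices in \cite{BJ}. Applying the local lemma to connected sets follows \cite{BL}. Obtaining thin subgraphs from the theorem of Marcus, Spielman and Srivastava \cite{MSS}, after enlarging the Laplacian, follows \cite{HO,AO}.

\medskip\noindent
\textbf{Organization:} Section~\ref{sec:prelim} collects the sampling tools. Section~\ref{sec:gate} gives the spider--gate construction, and Section~\ref{sec:embed} embeds it and proves Theorem~\ref{thm:absorber}. Section~\ref{sec:net} gives the bar--connector construction. We prove Theorem~\ref{thm:main} in Section~\ref{sec:proof} and discuss consequences and open questions in Section~\ref{sec:conc}.

\section{Preliminaries}\label{sec:prelim}
Logarithms are natural. In a hierarchy $a\ll b$, the constant chosen later is sufficiently small or large in terms of the other. For a matrix $P$ we write $P(S,U)=\sum_{u\in S,v\in U}P(u,v)$. In a $d$-regular graph, $P$ is the adjacency matrix divided by $d$, and
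\[
\partial S:=\tfrac1d\,e(S,\overline S),\qquad \cE(f):=\tfrac1d\sum_{uv\in E}(f(u)-f(v))^2 .
\]
A set $W$ is \emph{$\eps$-sparse} if $P(v,W)\le\eps$ for every vertex $v$. We need three classical results.

\begin{theorem}\label{thm:classic}
\begin{enumerate}
\item \textup{\cite{PRS}} For every $q$ there is $c_q$ such that every graph with maximum degree at most $\Delta$, where $\Delta\ge2$, and average degree at least $c_q\log\Delta$ has a $q$-regular subgraph.
\item \textup{\cite{WW}} If no set of fewer than $10$ edges separates two vertices of $U$, then there are edge-disjoint paths with ends in $U$ whose pairs of ends form a connected graph on $U$.
\item \textup{\cite{Sey}} Every $2$-edge-connected multigraph has a nowhere-zero $6$-flow. Hence it has an orientation in which every cut has at least a sixth of its edges in each direction.
\end{enumerate}
\end{theorem}

\subsection{The local lemma}
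\begin{lemma}\label{lem:lll}
Give each of finitely many independent variables a number $\eps_i\in(0,1]$, and let each bad event $E$ depend on a set $I(E)$ of variables. If
$\sum_{E:\,i\in I(E)}\Pr(E)\exp\big(\sum_{j\in I(E)}\eps_j\big)\le\eps_i/2$
for every $i$, then with positive probability no bad event occurs.
\end{lemma}
This is the asymmetric local lemma with $x(E)=\Pr(E)\exp(\sum_{j\in I(E)}\eps_j)$. We also use Chernoff's bound for a binomial variable $X$ of mean $\mu$ in the form
\begin{equation}\label{eq:chernoff}
\Pr\big(X\notin[\mu/2-k,\,2\mu+k]\big)\le2e^{-(\mu+k)/8}.
\end{equation}

\begin{lemma}\label{lem:choice}
Finitely many requests choose outcomes independently. Some pairs of outcomes conflict, and each request is in at most $1/100$ conflicts in expectation. A \emph{test} is a set $\tau$ of outcomes with a number $k(\tau)\ge1$, and $\mu(\tau)$ is the expected number of chosen outcomes in $\tau$. Suppose that $\sum_{\tau\ni\omega}2^{-k(\tau)}\le1/100$ for each outcome $\omega$. Then some conflict-free choice has at most $20\mu(\tau)+k(\tau)+1$ outcomes in every test.
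\end{lemma}
\begin{proof}
Put $m=\lceil20\mu+k\rceil$ and forbid each set of $m+1$ outcomes of $\tau$. In Lemma~\ref{lem:lll} with $\eps_i=1$, the sets containing $\omega$ contribute at most $\Pr(\omega)e^{m+1}\mu^m/m!\le e2^{-k}\Pr(\omega)$. Conflicts contribute at most $e^2/100$.
\end{proof}

Given weights in $[0,b]$ on the outcomes, we may take their dyadic classes as tests. The chosen outcomes then have total weight at most $40$ times its expectation plus $2(k+1)b$.

\subsection{Sampling quadratic forms}
A \emph{form} is a positive semidefinite quadratic form. If $A$ vanishes on the kernel of $B$, then $\tr_BA$ is the trace of $B^{-1}A$ modulo that kernel. When $A$ is the square of a linear functional, $\tr_BA=\sup A/B$.

\begin{theorem}[\cite{MSS}; {\cite[Theorems~1.1 and~1.5]{Bow}} for higher rank]\label{thm:mss}
Let $N$ be a form.
\begin{enumerate}
\item If $A_i$ are independent finitely supported random forms with $\sum\mathbb EA_i\preceq N$ and $\mathbb E\tr_NA_i\le\eps$, then $\sum A_i\preceq(1+\sqrt\eps)^2N$ with positive probability.
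\item If forms $A_i$ with sum $A\preceq N$ and $\tr_NA_i\le\eps$ are partitioned into pairs, then one can select one from each pair so that the selected sum differs from $A/2$ by at most $(2\sqrt\eps+\eps)N$.
\end{enumerate}
\end{theorem}

If $\mathbb E\tr_BA_i\le1$, then (i) with $N=\sum\mathbb EA_i+10B$ gives an outcome with
\begin{equation}\label{eq:upper}
\textstyle\sum A_i\preceq2\sum\mathbb EA_i+20B.
\end{equation}
If $\tr_BA_i\le1$ and $0<\delta<1$, then (ii) with $N=A+36\delta^{-2}B$ makes twice the selected sum differ from $A$ by at most $\delta A+36B/\delta$. We call this \emph{halving}; an unpaired form is paired with zero. By taking direct sums, both statements apply to $k$ families of forms at once, each with its own $B$, at the cost of replacing $B$ by $kB$.

We also use the following consequence of Hall's theorem. If a nonnegative matrix satisfies $P(S,U)\le\eta(|S|+|U|)$ for all sets $S$ of rows and $U$ of columns, then
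\begin{equation}\label{eq:split}
P=w+w'\quad\text{with $w,w'\ge0$, column sums of $w$ at most $\eta$ and row sums of $w'$ at most $\eta$.}
\end{equation}

\begin{lemma}\label{lem:sample}
Let objects $O_i$ have weights $\omega_i\ge0$. Consider at most $k$ families of forms $A_i$ with $\tr_BA_i\le1$, and put $A=\sum\omega_iA_i$ for each family.
\begin{enumerate}
\item Some multiset $I$ of objects satisfies $0.9A-O_k(B)\preceq\sum_IA_i\preceq1.1A+O_k(B)$ for every family.
\item For every $\eps>0$ there are $\alpha\in(0,\eps]$ and $K$, depending only on $k$ and $\eps$, as follows. Suppose that the objects are sets of at most $k$ vertices in a regular graph of degree $d\ge K$, and that those at any vertex have total weight at most $k$. Then some set $I$ of disjoint objects has an $\eps$-sparse union and satisfies, for every family,
\[
\textstyle\alpha A/2-KB\preceq\sum_IA_i\preceq2\alpha A+KB .
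\]
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), replace $O_i$ by $\lfloor2^m\omega_i\rfloor$ copies of weight $2^{-m}$, with $m$ large. Halve $m$ times, doubling the weights each time and using $\delta=2^{-j/2}/100$ when the weights are $2^{-j}$. Both errors form geometric series.

For (ii), add the families $\sum_{v\in O_i}f(v)^2$ and $\sum_{v\in O_i}(Pf(v))^2$, with $B=k\|f\|^2$ and $B=k\|f\|^2/d$, and apply (i). By the first family, each vertex lies in $O_k(1)$ chosen objects. The intersecting pairs therefore split into $O_k(1)$ matchings. Halve once along each, so that the survivors are disjoint. From now on there are boundedly many halvings, and we take $\delta$ small enough that their multiplicative errors are negligible.

Fix $\eta\ll\eps,1/k$. After further halvings, the second family shows that the union $W$ satisfies $\sum_{v\in W}(Pf(v))^2\le\eta^2\|f\|^2$. Hence \eqref{eq:split} applies to the columns of $P$ in $W$. Add the family $\sum_{u\in O_i}\sum_vw(v,u)f(v)^2$, with $B=k\eta\|f\|^2$, and halve $\lceil\log_2(10/\eps)\rceil$ more times. The final union $W'$ has $P(v,W')\le\eps/5+O_{k,\eps}(\eta)\le\eps$ for all $v$.
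\end{proof}

\subsection{Subgraphs that use little of every cut}
In a $d$-regular graph put $a_{uv}(f)=(Pf(u)-Pf(v))^2$ and $a_u=\frac1d\sum_{v\sim u}a_{uv}$. For a subgraph $W$ let
\[
\Theta_W:=\sum_{u\in V(W)}a_u+\sum_{e\in E(W)}a_e .
\]
Note that $\frac1d\sum_ea_e=\frac12\sum_ua_u\preceq\cE$. A vertex is \emph{unsettled} by $S$ if $S$ cuts at least $d/4$ of its edges. There are at most $8\partial S$ unsettled vertices, and a cut edge with no unsettled end has $a_e(\one_S)\ge1/4$. Hence
\begin{equation}\label{eq:cross}
S\text{ cuts at most }8\Delta(W)\,\partial S+4\Theta_W(\one_S)\text{ edges of }W.
\end{equation}

\begin{lemma}\label{lem:thin}
Let $\eps\le10^{-4}$. Suppose that $V(W)$ is $\eps$-sparse and $\Theta_W(\one_S)\le\eps(\partial S+1)$ for all $S$. Given $S'$ disjoint from $V(W)$, choose $S$ with $S\setminus V(W)=S'$ and $\partial S$ minimal.
\begin{enumerate}
\item At most $24\eps d(\partial S+1)$ edges cut by $S$ meet $V(W)$.
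\item Suppose that the graph is bipartite with sides $V^\pm$, that $W$ is a matching, and that $|S'\cap V^+|>|S'\cap V^-|$. Then at least $d(\partial S+1)/3$ edges avoiding $V(W)$ go from $S\cap V^+$ to $V^-\setminus S$. In particular, $W$ extends to a perfect matching.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $x=\eps(\partial S+1)$. By minimality, at most half of the edges at any $u\in V(W)$ are cut. For a cut edge $uv$ with $u\in V(W)$, either $v$ is unsettled or $a_{uv}(\one_S)\ge1/16$. There are at most $8xd$ edges of the first kind and $16xd$ of the second. This proves (i).

Consequently at most $192x$ vertices of $W$ are unsettled, and at most $196x$ edges of the matching $W$ are cut. Let $dc^\pm$ be the number of edges that avoid $V(W)$ and leave $S$ from $S\cap V^\pm$. Regularity gives $1\le c^+-c^-+220x$, while $\partial S\le c^++c^-+24x$. Adding these gives $c^+\ge(\partial S+1)/3$. The last assertion follows from Hall's theorem.
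\end{proof}

\section{The spider--gate construction}\label{sec:gate}
In this section we describe one enlargement of an absorber. We assume that the underlying paths are given; they will be found in Section~\ref{sec:embed}.

\subsection{Construction and choice of parameters}
Let $q$ be a large absolute constant. Given $K_1\ge1$, choose in turn
\[
K_1,q\ll L\ll1/\zeta\ll k\ll1/p\ll M .
\]
In this section, constants in $O(\cdot)$ depend only on $K_1,q,L$, and $o(\cdot)$ refers to $M\to\infty$.

\begin{definition}
A \emph{spider} is a tree with a \emph{centre}, $L$ legs centre--\emph{middle}--\emph{leaf}, and one leg centre--\emph{spur}. Its vertices are \emph{pins}. A \emph{frame} consists of disjoint spiders and a graph $\Gamma$ obtained by joining each pin to $M$ centres of other spiders. We require that $\Delta(\Gamma)\le K_1LM$ and that at most one edge joins any two spiders. The frame is \emph{realised} in a graph if the spiders are subgraphs and the edges of $\Gamma$ are internally disjoint paths of odd length with no pin as an inner vertex.
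\end{definition}

Let $P$ be the simple random walk on $\Gamma$. It is self-adjoint for $\langle f,g\rangle=\sum_v\frac{\deg v}{M}f(v)g(v)$. For a spider with centre $c$, summing over its pins, put
\[
\textstyle\varphi_1(g)=\sum_v\frac{\deg v}{M}g(v)^2,\qquad\varphi_2(g)=g(c)^2,\qquad\varphi_3(g)=\sum_v(g(v)-g(c))^2 .
\]
We distribute the spiders among disjoint classes $U$ with prescribed proportions $p_U$. There are classes $V_0,\dots,V_{k-1}$ of proportion $h:=1/(2k)$, a class $X_0$ of proportion $p/2$, and classes $X_i,Y_i$ of proportion $p_i:=(1-\zeta)^{i-1}p$ for $1\le i\le k$. We identify a class with its set of pins.

\begin{lemma}\label{lem:colour}
Let $t\ge M$, and fix a family of sets of spiders with each spider in at most $e^{\sqrt t}$ sets. The classes can be chosen so that every class $U$ satisfies the following.
\begin{enumerate}[label=\textup{(\textbf{A\arabic*})}]
\item\label{A1} $P(v,U)=p_U+o(1)$ for every pin $v$.
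\item\label{A2} For $j\le3$ and every $[0,1]$-valued function $s$ on the pins, the sum of $\varphi_j(Ps)$ over $U$ equals $p_U$ times its sum over all spiders, up to $o(\|s\|_1)$.
\item\label{A3} A set of $N$ spiders in the family has between $p_UN/2-t$ and $2p_UN+t$ members in $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assign spiders independently, and let $\xi$ be the indicator of $U$ minus $p_U$. Fix $\eps>0$ and put $\theta=M^{-1/2}$. For a set $S$ of pins, write $\varphi=\varphi_j(P\one_S)$ and consider the inequalities
\begin{equation}\label{eq:penalty}
\textstyle\pm\sum\xi\varphi\le\eps\theta^{-2}\sum\varphi^2+\eps\theta|S|,
\end{equation}
with sums over spiders. By Hoeffding's inequality, each fails with probability at most $e^{-\eps^2|S|/\theta}$. Each depends on $O(M|S|)$ spiders. Join two pins if they have neighbours in a common spider. Both sides of \eqref{eq:penalty} are additive over the components of $S$ in this graph, and a pin lies in $M^{O(r)}$ connected sets of size $r$. So Lemma~\ref{lem:lll} with $\eps_i=1/M$ gives \eqref{eq:penalty} for all $S$, together with \ref{A1} and, by \eqref{eq:chernoff}, \ref{A3}.

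Now average \eqref{eq:penalty} over a random $S$ containing each $v$ independently with probability $\theta s(v)$. The variable $P\one_S(v)$ has mean $\mu\le\theta$, variance at most $\mu/M$ and fourth moment $O(\mu\theta^3)$. Thus $\theta^2|\sum\xi\varphi_j(Ps)|=O((\eps\theta^2+\theta^3)\|s\|_1)$, which gives \ref{A2}.
\end{proof}

By polarisation, bounded nonnegative functions $s,s'$ satisfy $\langle\one_UPs,Ps'\rangle=p_U\langle Ps,Ps'\rangle+o(\|s\|_1+\|s'\|_1)$. From now on $g$ denotes $P\one_S/h$ for an arbitrary set $S$ of pins. Applying the last identity twice gives
\begin{equation}\label{eq:twice}
\langle\one_Ug,P\one_{U'}g\rangle=p_Up_{U'}\langle g,Pg\rangle+o(|S|).
\end{equation}
Summing over all spiders, put $N(g)=\sum\varphi_2(g)$ and $E(g)=\langle g,g-Pg\rangle+\sum\varphi_3(g)$. We write $\Err$ for any quantity of the form $O(pE(g))+o(|S|)$.

The construction has stages $0,\dots,k$. The \emph{inputs} $I_0$ are the centres of $X_0$. For $i\ge1$, the inputs $I_i$ are the centres of $X_i$ and the middles and spurs of $Y_i$. Fix $1\le i<k$.

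\begin{claim}\label{clm:cand}
Each leaf of $Y_i$ can be given two edges to $X_i$, called \emph{candidates}, so that each centre receives at most $13K_1L$ and, for all $S$, the sum of $(g(u)-g(v))^2$ over the candidates $uv$ is at most $\Err$.
\end{claim}
\begin{poc}
Split the edges from each leaf to $X_i$ evenly into two sets and pick one edge from each at random. An edge is picked with probability at most $3/(p_iM)$, so a centre expects at most $6K_1L$. By \ref{A1} and \eqref{eq:twice}, the sum of $(g(u)-g(v))^2$ over all $X_i$--$Y_i$ edges is $M(2p_i^2\langle g,g-Pg\rangle+o(|S|))$. Apply \eqref{eq:upper} to the forms $(Ps(u)-Ps(v))^2$, with $B=2\|s\|^2/M$, and to $f(\text{chosen centre})^2$, with $B=\|f\|^2$.
\end{poc}

At each leaf, one of the two candidates is declared \emph{active}; this choice may be arbitrary. The active edges form a bipartite graph on the spiders of $X_i\cup Y_i$. Its \emph{core} $Q$ is a $q$-regular subgraph with as many vertices as possible.

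\subsection{Gates and routes}
\begin{lemma}\label{lem:gates}
There is a set of core spiders of $Y_i$, called \emph{gates}, each with three marked edges of $Q$, such that any choice of one marked edge per gate extends to a perfect matching of $Q$. Moreover, for some $c_1=c_1(K_1,q)>0$ and all $S$, the sum of $g^2$ over the centres of the gates is at least $c_1p_iN(g)-\Err$.
\end{lemma}
\begin{proof}
Use the forms $a_e,a_u,\cE$ of the regular graph $Q$, and put $\tau_e=\tr_\cE a_e$. Let $r_e$ be the effective resistance across $e$ when all conductances are $1/q$. The identity $x^2/(1-x)=1/(1-x)-(1+x)$, applied to the walk matrix of $Q$, gives $\tau_e=r_e-2+2/q$. Let $R\subseteq V(Q)$ have $b$ outgoing edges. Foster's theorem and Rayleigh monotonicity give $\sum_{e\subseteq R}r_e\le q|R|$, and hence $\sum_{e\subseteq R}\tau_e\le|R|+b$.

Call $uv$ \emph{calm} if $a_{uv}$, $a_u$ and $a_v$ all have trace at most $q^{-1/2}$. Call a spider of $Y_i$ \emph{good} if it has at least three calm edges. By Markov's inequality, all but $3\sqrt q(|R|+b)+qb$ edges inside $R$ are calm. So $R$ contains at least $|R|/4-2b$ good spiders.

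The active graph has no $q$-regular subgraph outside the core. Count the active edges at $R\cap Y_i$ using Theorem~\ref{thm:classic}(i). For every set $R$ of spiders of $X_i\cup Y_i$ with $b$ outgoing active edges, we get
\[
|R\cap Y_i|\le|R|/100+52K_1|R\cap\text{good}|+105K_1b .
\]
We integrate this over the level sets of $\varphi_2(g)$. By \ref{A2}, the sum of $\varphi_2(g)$ over either class is $p_iN(g)+o(|S|)$. Also $|x^2-y^2|\le\delta'(x^2+y^2)+(x-y)^2/\delta'$ for all $\delta'>0$. So Claim~\ref{clm:cand} and \ref{A2} give, for any fixed $\delta=\delta(K_1,q)>0$,
\begin{equation}\label{eq:gradient}
\textstyle\sum|g(u)^2-g(v)^2|\le\delta p_iN(g)+\Err .
\end{equation}
Here the sum runs over the pairs (centre, pin) in spiders of $Y_i$ and the pairs of centres of spiders joined by a candidate. It follows that $\sum_{\text{good}}\varphi_2(g)\ge p_iN(g)/(100K_1)-\Err$.

Mark three calm edges at each good spider. Apply Lemma~\ref{lem:sample}(ii) in $Q$, with $\eps=10^{-5}$, to these stars with weight $1/q$ each. The first family is $\Theta_{\text{star}}$, with $B=7q^{-1/2}\cE$ and weighted sum at most $3\cE$. The second is $\varphi_2(Ps)$, with $B=\|s\|^2/M$. As $q$ is large, the union of the chosen stars satisfies the hypothesis of Lemma~\ref{lem:thin}, and so does every matching in it. The second family gives the required lower bound.
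\end{proof}

The \emph{outputs} of stage $i$ are obtained from $I_i$ as follows. Within the core, replace the centres of $X_i$ by the centres of $Y_i$, and the middles by the leaves. Then delete the centre and the spur of each gate. The outputs of stage $0$ are just $I_0$.

\begin{lemma}\label{lem:routes}
For $0\le i<k$, the outputs of stage $i$ can be joined to distinct vertices of $I_{i+1}$ by disjoint \emph{routes}, which use edges of $\Gamma$ and pass only through spiders of $V_i$.
\end{lemma}
\begin{proof}
Let $\mathcal O$ be the set of outputs. We first show that, for some $\beta\in(0,p]$ independent of $M$,
\begin{equation}\label{eq:gain}
\textstyle\sum_{\mathcal O}g^2+\beta N(g)\le\sum_{I_{i+1}}g^2+\Err .
\end{equation}
For $i=0$ this follows from \ref{A2}. For $i\ge1$, take $\delta=c_1/10$. As in \eqref{eq:gradient}, $\sum_{I_j}g^2$ differs from $(L+2)p_jN(g)$ by at most $\delta p_jN(g)+\Err$. Since the core is regular, \eqref{eq:gradient} also bounds the effect of the two replacements. The deletions save at least $c_1p_iN(g)-\Err$. As $(L+2)\zeta\le c_1/5$, we obtain \eqref{eq:gain}.

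Suppose that the routes do not exist, and apply Menger's theorem with the spiders of $V_i$ contracted. We obtain a set $Z$ of $z$ spiders and sets $\mathcal O'\subseteq\mathcal O$, $I'\subseteq I_{i+1}$ with $z+|I'|<|\mathcal O'|$, such that $Z$ separates $\mathcal O'$ from $I_{i+1}\setminus I'$. Let $S$ consist of the spiders of $V_i$ reachable from $\mathcal O'$ while avoiding $Z$, and put $u=P\one_Z/h$.

By \ref{A1}, $g\le1+o(1)$ everywhere and $g\ge1-o(1)-u$ on $S\cup\mathcal O'$. Also $g=0$ on $I_{i+1}\setminus I'$ and on $V_i\setminus(S\cup Z)$, and $\sum_Uu=O(p_Uz/h)$ for every class $U$. Consequently
\[
\textstyle|\mathcal O'|\le\sum_{\mathcal O}g^2+O(pz/h)+o(|S|),\qquad\sum_{I_{i+1}}g^2\le|I'|+o(|S|),
\]
and $\|\one_{V_i}g-\one_S\|_1=O(z)+o(|S|)$. The last estimate gives $N(g)\ge|S|/(3L)-O(z)$. Together with \ref{A2} and \eqref{eq:twice}, it also gives
\[
\textstyle\sum\varphi_3(g)=O(z/h)+o(|S|),\qquad\langle g,Pg\rangle\ge\langle\one_S,1\rangle/h-O(z/h)-o(|S|).
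\]
Since $\langle g,g\rangle\le(1+o(1))\langle\one_S,1\rangle/h$, we have $E(g)=O(z/h)+o(|S|)$. Now \eqref{eq:gain} yields $|\mathcal O'|\le|I'|+O(pz/h)\le|I'|+z$, a contradiction.
\end{proof}

\subsection{The construction enlarges an absorber}
Suppose that the frame is realised. Along an active candidate, call the vertices alternately \emph{tails} and \emph{heads}, starting with a tail at the centre in $X_i$. The leaf is then a head. On the inner vertices of an inactive candidate, use the opposite names.

\begin{proposition}\label{prop:enlarge}
Let the frame be realised disjointly from an absorber $A$, and give each candidate an integer label. Suppose that there are disjoint paths, called \emph{links}, with interiors outside $A$ and the frame, such that each inner vertex of a candidate and each vertex of $I_k$ is an end of exactly one link. Suppose also that each link either joins such a vertex to a port of $A$, or joins a head of some label $j$ to a tail of label $j+1$ in the same stage. Then there is an absorber whose ports include $I_0$, in which the routes from $I_0$ are pendant paths.
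\end{proposition}
\begin{proof}
A perfect matching of the core gives a matching in the realisation, as follows. If a candidate is in the perfect matching, take the perfect matching of its path and the middle--centre edge of its leg. On every other candidate, take the perfect matching of its inner vertices. On every other leg of a core spider of $Y_i$, take the middle--leaf edge. Add the routes, the links and the centre--spur edge of each gate.

Every vertex involved now has degree two, except the linked ports of $A$ and the inputs at which no route arrives. The latter, with the unlinked ports of $A$, are the new ports. Their number is even. Given a perfect matching $\pi$ on them, it suffices to choose the matchings so that no cycle forms outside $A$. The result is then a set of paths pairing up the ports of $A$, and $A$ completes it.

We choose the matchings in order of increasing stage. Stage $i$ comprises its inputs, matched vertices, links and outgoing routes, without the last vertices of these routes. Once the earlier stages are fixed, call two vertices of $I_i$ \emph{partners} if they are joined by a path that uses only $\pi$ and the earlier stages. Each input has at most one partner.

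Each gate has three middles on the legs of its marked edges. Draw an arc from one gate to another, possibly itself, if one of these middles is the partner of the other's spur. In-degrees are at most one, so the directed cycles are disjoint. Discard the middle responsible for one arc of each cycle. Every gate keeps at least two middles, and we pair two of them. A union of two matchings is bipartite, so we can choose one middle per gate with no two chosen middles partners. By Lemma~\ref{lem:gates}, the corresponding marked edges extend to a perfect matching of the core. Each gate now carries a path middle--centre--spur.

Suppose that a cycle has formed, and let $i$ be the last stage it meets. If it meets stage $i$ outside the three-vertex gate paths, follow it forwards: from inputs and tails across matching edges, from heads along links, and from outputs along routes. Labels increase along links, so we reach a port of $A$ or stage $i+1$. Both are impossible. Hence the cycle consists of gate paths whose ends are joined as partners. No two of its middles are partners, so each is the partner of a spur. This gives a directed cycle of undiscarded arcs, a contradiction.
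\end{proof}

\section{Embedding the construction}\label{sec:embed}
Let $J$ and $P$ be as in Theorem~\ref{thm:absorber}, and put $n=|V(J)|$. Take $K_1$ large in terms of $K$ and fix the parameters of Section~\ref{sec:gate}. Constants in $O(\cdot)$ may now depend on all of these, except that constants in exponents are absolute.

\subsection{Random walks and light sets}
The minimum degree of $J$ is at least $\Delta/(2K)$, so $P^s(u,v)\le2K/\Delta$ for $u\ne v$, by induction on $s$. Morris and Peres \cite[Theorem~1]{MP} proved that $|P^s(u,v)-1/n|\le1/x$ once $s\ge1+\int_4^{4x}4\,dy/(y\phi(y)^2)$, where $\phi(y)$ is the minimum of $P(S,\overline S)/|S|$ over $|S|\le\min\{y,n/2\}$. By \eqref{eq:profile}, this integral is $O(\log^5(12x))$. Put $\eta(s)=\Delta^{-1}e^{-s^{1/6}}$. Then
\begin{equation}\label{eq:heat}
|P^s(u,v)-1/n|=O(e^{-s^{1/6}}),\qquad\text{and}\qquad P^s(u,v)\le\eta(s)^{1/3}+1/n\ \text{ if }u\ne v .
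\end{equation}
An upper or lower bound on $P^s(\cdot,Y)$ that holds at every vertex persists as $s$ increases.

Throughout this section, \emph{all distances are multiplied by} $\Lambda:=\log(2\Delta)$. Thus
\begin{equation}\label{eq:ball}
\dist(u,v)\le r\ \Longrightarrow\ P^{\lfloor r/\Lambda\rfloor}(u,v)\ge e^{-r},\qquad\Lambda s\ge r\ \Longrightarrow\ \eta(s)\le e^{-r^{1/7}/2}.
\end{equation}
A \emph{level} is an integer $\lambda$ with $\lambda_0\le\lambda\le\frac12\log n$, where $\lambda_0$ is a large constant. Here $o(1)$ refers to $\min\{\Delta,\lambda_0\}\to\infty$. At level $\lambda$ put
\[
\rho=e^{-\lambda},\quad T=2\lambda^7,\quad r_0=\lambda^{1/2},\quad r_{j+1}=r_j^{1/10},\quad\ell(s)=(2s+2)^{2/a},\quad a=10^5 .
\]
Then $1/n\le\rho^2$ and $\ell(3T)\le r_3$.

A set has \emph{polynomial growth up to $r_*$} if it has $O((1+r)^{O(1)})$ vertices in every ball of radius $r\le r_*$. A set $Y$ is \emph{light} if, for an absolute constant $b\in(0,1/4]$,
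\[
P^s(v,Y\setminus\{v\})\le\eta(s)^b+\rho e^{O(r_3)}\qquad\text{for all $v$ and $s$.}
\]
A bounded union of light sets is light, and $P^s(\cdot,Y)\le\rho e^{O(r_3)}$ for $s\ge T/2$.

\begin{lemma}\label{lem:light}
Let $Y$ have polynomial growth up to $r_*$, where $r_3/4\le r_*\le r_0$. Suppose that $P^s(v,Y\setminus\{v\})\le W\eta(s)^b+\rho e^{O(r_3)}$ for all $v$ and $s\le T$, where $\log W\le r_*^{1/8}$. Then $Y$ is light.
\end{lemma}
\begin{proof}
If $\Lambda s\le r_*$, use the growth bound and \eqref{eq:heat}. If $\Lambda s>r_*$ and $s\le T$, then $W\eta(s)^{b/2}\le1$ by \eqref{eq:ball}. The bound at time $T$ covers all later times.
\end{proof}

The \emph{shadow} of a walk $\omega_0\omega_1\cdots\omega_T$ is the union of the balls of radius $\ell(s)$ around $\omega_s$. A long random walk occasionally crowds a small ball, so we straighten it first.

\begin{lemma}\label{lem:straight}
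The ends of a walk of length $t\le2T$ are joined by a \emph{straightened} path with at most $5T^2$ vertices and polynomial growth at all radii, each of whose vertices lies within $\ell(\min\{s,t-s\})$ of some $\omega_s$.
\end{lemma}
\begin{proof}
Give $v$ the cost $\min_s(1+\min\{s,t-s\})^{-2}(1+\dist(v,\omega_s))^a$, and take a cheapest path. The walk costs at most $4$, which gives the bounds on order and distance. Within a ball of radius $r$, costs differ by a factor of at most $(1+2r)^a$, and any two vertices are joined by a path with at most $1+2r$ vertices. By minimality, our path has at most $(1+2r)^{a+1}$ vertices in the ball.
\end{proof}

By \eqref{eq:heat}, a straightened path $Q$ satisfies $P^s(v,Q\setminus\{v\})\le\eta(s)^{1/4}+5T^2/n$, so it is light. Put $[u,y]=\min\{r_0,\dist(u,y)\}$. A walk from $u$ is \emph{safe for $Y$} if its shadow is at distance more than $[u,y]^{1/10}$ from each $y\in Y$. Define the symmetric kernel
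\[
\cG(u,y)=e^{2[u,y]^{1/10}}\sum_{s\le3T}(s+1)^2e^{2\ell(s)}P^s(u,y).
\]
By \eqref{eq:ball}, it bounds the probability that a random walk from $u$ is unsafe for $\{y\}$. It also bounds the probability that the shadows of independent walks from $u$ and $y$ come within $[u,y]^{1/10}$ of each other.

If $Y$ is light and $r$ is large, then
\begin{equation}\label{eq:green}
\sum_{y\in Y:\,[u,y]\ge r}\cG(u,y)\le e^{-r^{1/9}} .
\end{equation}
Indeed, vertices with $x\le[u,y]<x+1$ contribute only when $\Lambda s\ge x$. By \eqref{eq:ball}, their total is at most $e^{2(x+1)^{1/10}}(e^{-bx^{1/7}/4}+\rho^{1/2})$, and we sum over $x=r,r+1,\dots$ up to $r_0$. Distinct vertices have $[u,y]\ge\min\{\Lambda,r_0\}$, so in particular $\cG(u,Y\setminus\{u\})=o(1)$.

\subsection{Points, teeth and bridges}
In this subsection $\Psi$ is a light set, which will contain everything built so far.

\begin{lemma}[Points]\label{lem:points}
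Let $\rho\le\rho'\le\rho e^{O(r_3)}$. There is a light set $Z$ whose points are at distance more than $5r_0$ from each other and from $\Psi$, such that $P^{T/2}(\cdot,Z)\le5\rho'$ and $P^{T/2}(\cdot,Z\cap V')\ge\rho'/(20K)$ for each side $V'$ of $J$.
\end{lemma}
\begin{proof}
Include each vertex at distance more than $5r_0$ from $\Psi$ independently with probability $\rho'$. Forbid pairs at distance at most $5r_0$. For every $v$, side $V'$ and $s\le T$, split the eligible vertices of $V'\setminus\{v\}$ into dyadic classes of $P^s(v,\cdot)$. For each class, forbid the event in \eqref{eq:chernoff} with $k=100(\Lambda s+\lambda)$. A vertex lies in at most $e^{5r_0}$ close pairs and $(2\Delta)^s$ classes of time $s$. So Lemma~\ref{lem:lll} applies with $\eps_i=\rho'/100$.

At time $T/2$, each side has mass at least $1/(4K)$, and the ineligible vertices have mass $o(1)$ by \eqref{eq:ball}. Summing over classes gives both bounds. Lemma~\ref{lem:light} gives lightness.
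\end{proof}

We choose paths by Lemma~\ref{lem:choice}, always with the following \emph{standard tests}. Suppose that each straightened path lies in the shadows of one or two walks of length $T$. Suppose that the laws of all these walks sum to at most $W\sum_{u\in U}\mathcal L_u$, where $U$ is light and $\mathcal L_u$ is the law of the random walk from $u$. For each $v$ and $s\le T$, give a path $Q$ the weight $P^s(v,Q\setminus(U\cup\{v\}))$. By \eqref{eq:ball}, the expected total weight is at most
\[
W\sum_{t\le T}e^{\ell(t)}\sum_{u\in U}\sum_{y\ne u,v}P^{t+\lfloor\ell(t)/\Lambda\rfloor}(u,y)P^s(y,v)\le W\big(\eta(s)^{b/2}+\rho e^{O(r_3)}\big).
\]
Here we use the lightness of $U$ for $u\ne v$, and \eqref{eq:heat} for $u=v$. A path has positive weight for at most $5T^2(2\Delta)^s$ vertices $v$, so we may test these weights with $k=O(\Lambda s+\lambda)$. If $W\le e^{O(r_3)}$, the union of the chosen paths then satisfies the inequality in Lemma~\ref{lem:light}, with $O(\lambda W)$ and $b/2$ in place of $W$ and $b$. The resulting exponents depend on those of $U$ and not on those of $\Psi$.

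\begin{lemma}[Teeth]\label{lem:teeth}
Let $U'\subseteq U\subseteq\Psi$, where $U$ has polynomial growth up to $r_2/2$. There are disjoint paths, called \emph{teeth}, one from each $u\in U$, lying in the shadow of a walk that is safe for $\Psi\setminus\{u\}$. The other end of a tooth, its \emph{tip}, is at distance more than $r_0$ from $\Psi$ and from all other teeth. The union of the teeth is light and has polynomial growth up to $r_3/4$. The tips belonging to $U'$ have $P^T$-mass at most $80\max_vP^T(v,U')+o(\rho)$ from every vertex.
\end{lemma}
\begin{proof}
From each $u$ take a walk of length $T$, conditioned to be safe and to end at distance more than $r_0$ from $\Psi$. This event has probability $1-o(1)$. Straighten the walk. Walks from $u$ and $u'$ conflict if their shadows come within $[u,u']^{1/10}$, or if one ends within $r_0$ of the other's shadow. A request expects at most $4\cG(u,U\setminus\{u\})+\rho e^{2r_0}=o(1)$ conflicts. Apply Lemma~\ref{lem:choice}, testing also the weights $P^T(v,\text{tip})$ for $U'$.

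Teeth meeting a ball of radius $r\le r_3/4$ start within $(2r)^{10}\le r_2/2$ of one another. This gives the growth bound, and Lemma~\ref{lem:light} applies.
\end{proof}

Next we join \emph{terminals} $Z\subseteq\Psi$. Each $z\in Z$ lies in a \emph{private set} $\psi(z)\subseteq\Psi$, and one of the following holds.
\begin{enumerate}[label=\textup{(\textbf{B\arabic*})}]
\item\label{B1} Terminals are at mutual distance at least $r_0$, $\psi(z)\cap Z=\{z\}$, $\dist(z,\Psi\setminus\psi(z))\ge r_2$, and $W\le e^{O(r_3)}$.
\item\label{B2} The private sets partition $Z$, have size $O(1)$, and are each at distance at least $r_0$ from the rest of $\Psi$. Also $P^T(\cdot,Z)=O(\rho)$ and $W=O(1)$.
\end{enumerate}
A request is a pair $(u,Z')$ with $u\in Z$, $Z'\subseteq Z$ and $\delta\le P^T(\cdot,Z')\le O(\delta)$, where $\delta>0$ depends on $Z'$. We assume either that $\delta=\Omega(\rho)$ for all requests, or that all targets are single vertices and the requests specify distinct pairs of distinct private sets. The \emph{load} of a group of requests is $\max_{z,v}\sum P^T(u,v)/\delta$, where the sum is over its requests with $z\in Z'$.

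\begin{lemma}[Bridges]\label{lem:bridges}
Suppose that each terminal makes at most $W$ requests, that the total load is at most $W$, and that the requests are partitioned into groups. Then each request can be given a straightened path from $u$ to $Z'\setminus\psi(u)$, called a \emph{bridge}, such that the following hold.
\begin{enumerate}
\item A bridge lies in the shadows of two walks, one from each end $z$, which is safe for $\Psi\setminus\psi(z)$.
\item Two bridges are at distance more than $r_2$ unless they have ends in a common private set, and no two join the same pair of private sets. Under \ref{B2}, bridges are internally disjoint and have no inner vertex in $Z$.
\item A group of load $w$ sends at most $40w+20$ bridges to any terminal.
\item Any subfamily with $O(1)$ bridges at each private set has a light union, of polynomial growth up to $r_2/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
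Take a walk of length $2T$ from $u$, conditioned to end in $Z'$, and read its two halves from their outer ends. The first half has law $O(\mathcal L_u)$. The second equals a given walk $\omega$ from $z\in Z'$ with probability at most $\mathcal L_z(\omega)P^T(u,\omega_T)/\delta$. So all halves together have law $O(W)\sum_z\mathcal L_z$.

The first half is safe with probability $1-o(1)$ by \eqref{eq:green}. The same holds for the second half if $|Z'|=1$. Otherwise, split the walk at a time when its second half comes too close to $y$, and apply \eqref{eq:ball} to both parts. The failure probability is at most
\[
\frac1\delta\sum_{y\in\Psi}\ \sum_{t=T}^{3T}P^t(y,u)\sum_{z\in Z':\,y\notin\psi(z)}\cG(z,y)\le e^{O(r_3)}e^{-r_2^{1/9}}=o(1).
\]
Under \ref{B2} we also require the shadow from $z$ to avoid $\psi(z)\setminus\{z\}$. For the first half this follows from \eqref{eq:green}. For the second, the same splitting bounds the failure probability by $\sum_{s\le T}e^{2\ell(s)}(\eta(s)^{1/3}+1/n)\cdot O(\rho/\delta)=o(1)$. When $\delta=\Omega(\rho)$, the walk ends in any given private set with probability $O(\rho)$. We condition on all these requirements, at most doubling the laws, and straighten the walk.

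Pairs that violate (ii) conflict. Fix a possible bridge $Q$. It is at distance more than $r_1$ from all terminals outside its two private sets. By \eqref{eq:green}, the expected number of halves from such terminals with shadows within $r_2$ of $Q$ is $O(WT^2)e^{-r_1^{1/9}}=o(1)$. Under \ref{B2}, the halves from each of the $O(1)$ remaining terminals $z$ meet $Q\setminus\{z\}$ at most $O(\cG(z,Q\setminus\{z\}))=o(1)$ times in expectation. Parallel bridges contribute $O(W\rho)$.

Apply Lemma~\ref{lem:choice}, adding a test with $k=10$ for each group and terminal. This gives (i)--(iii). Part (iv) follows from (ii) and Lemma~\ref{lem:light}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:absorber}}
We work downwards from the top level. At level $\lambda$ we use a set $\Phi_\lambda$ of vertices and obtain an absorber $A_\lambda$ inside $\Phi_{\ge\lambda}:=\bigcup_{\lambda'\ge\lambda}\Phi_{\lambda'}$. A subset $\Pi_\lambda$ of its ports consists of points from Lemma~\ref{lem:points}. We maintain the following.
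\begin{enumerate}[label=\textup{(\textbf{C\arabic*})}]
\item\label{C1} $\Phi_\lambda$ is light, has polynomial growth up to $r_3/4$, and is at distance at least $r_2$ from $\Phi_{\ge\lambda+2}$.
\item\label{C2} $p\rho/(200K)\le P^{T/2}(\cdot,\Pi_\lambda)\le11p\rho$.
\item\label{C3} Each $z\in\Pi_\lambda$ is at distance at least $r_0$ from $\Phi_{\ge\lambda+1}$. It has a private set $\psi(z)\subseteq\Phi_\lambda$ that meets $A_\lambda$ only in a pendant path ending at $z$, and $\dist(z,\Phi_{\ge\lambda}\setminus\psi(z))\ge r_2$.
\end{enumerate}
Each $\Phi_\lambda$ arises from fresh points and $\Pi_{\lambda+1}$ in boundedly many steps, so its lightness exponents do not deteriorate from level to level.

\begin{claim}
$\Phi_{\ge\lambda}$ is light.
\end{claim}
\begin{poc}
Fix $v$ and $s$. By \ref{C1}, at most two levels with $r_3\ge4\Lambda s$ meet the ball of radius $\Lambda s$ around $v$. They contribute at most $\eta(s)^{1/4}+\rho$, by the growth bound. There are $(4\Lambda s)^{O(1)}$ other levels. Sum their lightness bounds and halve the exponent $b$; the density terms form a rapidly decreasing series.
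\end{poc}

\noindent\textbf{The top level.} Here $P^{T/2}(u,v)=(1+o(1))/n$. Put $N=\lfloor p\rho n\rfloor$ and take points of density $\rho$. Choose $N$ disjoint quadruples, each with two points on each side, and join each into a cycle by Lemma~\ref{lem:bridges} under \ref{B2}. Grow a tooth from every vertex of these even cycles. Let $\Pi_\lambda$ consist of $2N+2$ further points. By Lemma~\ref{lem:bridges} under \ref{B1}, we can join the tips and these points according to any prescribed matching.

An even cycle has two perfect matchings. Suppose that $v_1,\dots,v_5$ are consecutive on it and that we join $v_2$ to $v_4$ by an outside path. One matching then joins $v_1$ to $v_3$ through this path, and the other joins $v_3$ to $v_5$. So the cycle behaves like one that is shorter by two. Repeating this turns each cycle into a \emph{switch}: it has four free ends and two states, which cover it by two paths with different pairings of the ends.

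Join consecutive switches by one path each, and join the other $2N+2$ ends to $\Pi_\lambda$. Given $\pi$, choose states that minimise the number of cycles. The two paths of each switch lie on one cycle, since otherwise changing its state would merge two cycles. Hence there is only one cycle, and we have an absorber. Properties \ref{C1}--\ref{C3} hold, with $\psi(z)$ the bridge at $z$ together with its tooth, without the first vertex of the tooth.

\medskip\noindent\textbf{The frame.} Suppose that level $\lambda+1$ is complete. Take points of density $\rho$ as centres. Each centre chooses a spider whose legs are simple random walks, conditioned to be disjoint and to avoid $\Psi$ and the other centres. Intersecting spiders conflict. A step of the simple walk has probability at most $4K$ times that under $P$, so lightness shows that all failures and conflicts have expectation $o(1)$.

Lemma~\ref{lem:choice}, with the standard tests applied to the legs, gives disjoint spiders whose pins form a light set $Z$ with $P^T(\cdot,Z)\le K'L\rho$. Here and below, $K'$ denotes constants depending only on $K$. Each spider is at distance at least $\max\{\Lambda,5r_0-4\Lambda\}\ge r_0$ from everything else.

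Let each pin make $M$ requests to the centres on the opposite side. The load is at most $K'LM$, so Lemma~\ref{lem:bridges} under \ref{B2} realises a frame. Apply Lemma~\ref{lem:colour} with $t=(2\Lambda T)^2$ to the dyadic classes of $P^{T/2}(v,\text{centre})$ and of $P^T(v,\text{spider})$, for all $v$, omitting the spider that contains $v$. By \ref{A3} and \eqref{eq:heat}, the set $\Pi_\lambda:=I_0$ satisfies \ref{C2}, and $P^T(\cdot,I_k)\le K'Lp_k\rho$. Choose the candidates by Claim~\ref{clm:cand}.

\medskip\noindent\textbf{The links.} Grow teeth from $U'=I_k$ and from the inner vertices of all candidates. Call the tips of the latter \emph{ends}. Choose an integer $D$ with $e^{r_3}\le D\le e^{O(r_3)}$ and $P^T(\cdot,\text{ends})\le D\rho$. Take new points of density $D^2\rho$, called \emph{hubs}, and put $m=D^{20}$.

Each end makes $m$ requests to the hubs. Each hub and each tip of $I_k$ makes $m$ requests to the \emph{old ports} $\Pi_{\lambda+1}$. By safety, the new frame and teeth are at distance more than $r_2$ from the old ports, so Lemma~\ref{lem:bridges} applies under \ref{B1}. A hub receives $O(m/D)$ bridges. An old port receives $O(mD^2)$ bridges from hubs. From the tips of $I_k$ it receives at most $K'Lmp_k/p+o(m)\le m/100$, since $k$ is large.

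Make the following independent uniform choices. Each leaf chooses its active candidate, and each candidate chooses a label in $\{1,\dots,D^4\}$. Each old port chooses a sign. Each hub chooses a type $(i,j)$ with $1\le i<k$ and $0\le j\le D^4$. It \emph{serves} the heads of label $j$ and the tails of label $j+1$ in stage $i$, and it is \emph{extreme} if $j\in\{0,D^4\}$. Let $m'$ be $m$ divided by the number of types, so that $m'\ge D^{15}$. We can arrange that
\begin{itemize}
\item each end has $(1\pm D^{-4})m'$ bridges to hubs that serve it;
\item each hub has bridges from at most $m'/2$ served heads and $m'/2$ served tails, and these two numbers differ by at most $D^{-4}m'$ unless the hub is extreme;
\item each hub and each tip of $I_k$ has at least $m/3$ bridges to old ports of each sign;
\item each old port has at most $m/100$ bridges from extreme hubs.
\end{itemize}
Indeed, an inner vertex is equally likely to be a head or a tail, so the difference in the second item has mean zero. The choices at one leaf affect at most $10T^2$ ends. By Hoeffding's inequality each condition fails with probability at most $e^{-D}$, and each depends on $D^{O(1)}$ others. So the local lemma applies.

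Let each head send one unit of flow evenly to the hubs that serve it, and let each tail draw one unit in the same way. Each hub sends its surplus evenly to positive old ports, or draws its deficit evenly from negative ones. Each tip of $I_k$ sends one unit evenly to positive old ports. A hub carries at most one unit, and its imbalance is $O(D^{-4})$ unless it is extreme. An old port therefore carries at most $6/100+O(D^{-2})<1$.

Take an integral flow with the same supplies and demands and with capacity one at hubs and old ports. Discard any unit that runs between two old ports. Each remaining unit uses a connected union of teeth and bridges. These unions are disjoint, and each contains a link. If a link meets the pendant path of its old port, we shorten that path, which preserves the absorber. Proposition~\ref{prop:enlarge} now gives $A_\lambda$.

Let $\Phi_\lambda$ consist of the frame, the teeth, the hubs and the bridges used by the flow. For $z\in\Pi_\lambda$, let $\psi(z)$ be its spider together with the interiors of the frame edges at that spider. No tooth starts in $\psi(z)$. By safety, the other frame edges and the bridges are at distance more than $r_1$ from $z$, and hence the teeth are at distance more than $r_2$. The same reasoning bounds the distance from $\Phi_\lambda$ to $\Phi_{\ge\lambda+2}$. Thus \ref{C1} and \ref{C3} hold. At level $\lambda_0$, property \ref{C2} proves Theorem~\ref{thm:absorber}. \qed

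\section{The bar--connector construction}\label{sec:net}
From now on $G$ is an $n$-vertex $d$-regular graph with $h(G)\ge C$, so that $d\ge C$. Here $o(1)$ refers to $C\to\infty$ with all other constants fixed. Let $H$ be the bipartite double cover of $G$, with sides $V^\pm$ and edges $u^+v^-$ for $u\sim v$.

\subsection{Thin subgraphs}
If $G$ is close to bipartite, then $H$ has a sparse cut. Up to small changes, it has only one.

\begin{lemma}\label{lem:cover}
There is $S_0\subseteq V(H)$ such that every $S\subseteq V(H)$ equals $S^*\triangle S'$, where $S^*\in\{\varnothing,V(H),S_0,\overline{S_0}\}$, $\partial S^*\le\partial S$ and $|S'|\le16d\,\partial S/C$.
\end{lemma}
\begin{proof}
Let $(A,B)$ be a maximum cut of $G$. It contains at least half of the edges of every cut. Put $S_1=A^+\cup B^-$. Classify each $v\in V(G)$ by which of $\varnothing,V(H),S_1,\overline{S_1}$ agrees with $S$ on $\{v^+,v^-\}$. An $A$--$B$ edge between different classes has a lift that is cut by $S$. The three smallest classes each have at most $n/2$ vertices, so their total size is at most $4d\,\partial S/C$. Thus $S$ is within $8d\,\partial S/C$ of one of the four sets. Let $S_0$ minimise $\partial S$ among the sets with $|S\triangle S_1|\le8d\,\partial S/C$.
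\end{proof}

Sets of at most $d/2$ vertices satisfy $\partial S'\ge|S'|/2$. Hence
\begin{equation}\label{eq:small}
\partial S\le C/32\quad\Longrightarrow\quad|S'|\le4\partial S .
\end{equation}
The same holds in $G$, with $S^*\in\{\varnothing,V(G)\}$.

Write functions on $V(H)$, up to an additive constant, as $F=f+t\one_{S_0}$, and put
\[
\cD(f,t):=\cE(F)+C\|f\|^2/d+t^2 .
\]
By Lemma~\ref{lem:cover}, every $\one_S$ has a representation with $\cD\le17(\partial S+1)$. A subgraph $W$ of $G$ is \emph{$\eps$-thin} if $V(W)$ is $\eps$-sparse and $\Theta_W\preceq\eps\cD$, where $\Theta_W$ is computed for the preimage of $W$ in $H$. Thinness adds under unions. Put $\eps_0=10^{-6}$. Then Lemma~\ref{lem:thin} applies to $2\eps_0$-thin subgraphs, in both $G$ and $H$.

For a form $B\succeq\cD$, let $\psi$ be a $B$-unit vector that is $B$-orthogonal to the hyperplane $t=0$. If $\mu,\mu'$ are probability vectors with entries $O(1/d)$, then
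\begin{equation}\label{eq:trace}
A=\langle\mu-\mu',F\rangle^2\quad\text{satisfies}\quad\tr_BA\le o(1)+A(\psi),
\end{equation}
because $A=O(\|f\|^2/d)=o(B)$ on the hyperplane.

Suppose that the objects in Lemma~\ref{lem:sample}(ii) are subgraphs of $G$, and that those at any edge have total weight at most $k/d$. The weighted sum of their forms $\Theta$ is at most $3k\cE$. By \eqref{eq:trace} and Markov's inequality, after discarding objects of total weight $O_{k,\eps}(1)$ we have $\tr_\cD\Theta\le\alpha^2/K$ for all the others. Include these forms as a family. The chosen union $W$ then satisfies $\Theta_W\preceq7k\alpha\cD$, so it is as thin as we wish. We call this \emph{thin sampling}.

\subsection{Networks that cross every cut}
\begin{lemma}\label{lem:network}
For every $\eps\in(0,\eps_0]$ there is $\kappa\in(0,1)$ such that the following holds for large $C$. Let $G^*\in\{G,H\}$, and let $W_0\subseteq G$ be $\eps_0$-thin. Then $G^*$ has subgraphs $N_1,N_2$ of maximum degree three, whose common vertices form a set $Z$ of \emph{sockets} that are leaves in both, such that
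\begin{enumerate}[label=\textup{(\textbf{D\arabic*})}]
\item\label{D1} $N_1\cup N_2$ projects injectively onto an $\eps$-thin subgraph of $G-V(W_0)$;
\item\label{D2} every vertex of $G^*$ has at least $\kappa d$ neighbours in $Z$;
\item\label{D3} for every $S\subseteq V(N_j)$ that cuts $e$ edges of $N_j$, there is $\widetilde S\subseteq V(G^*)$ with $\widetilde S\cap Z=S\cap Z$ and $\kappa\,\partial\widetilde S\le e+1$;
\item\label{D4} every component of $N_j$ has a socket, and every cycle of $N_1\cup N_2$ has a vertex of degree two that is not a socket.
\end{enumerate}
\end{lemma}
\begin{proof}
We use four rounds of thin sampling, each $\eps/4$-thin. Let $L$ be large in terms of $\eps$. A \emph{bar} is a path of $G^*$ with $2L+1$ vertices that projects injectively. Its middle vertex is its socket, and the two remaining paths are its first and second \emph{arms}.

\begin{claim}
There are disjoint bars avoiding $W_0$, with an $\eps/2$-thin union, and a constant $\kappa_1>0$, such that for each of the three central positions, every vertex has at least $\kappa_1d$ neighbours in that position.
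\end{claim}
\begin{poc}
Give each bar avoiding $W_0$ weight $d^{-2L}$. Every vertex outside $W_0$ has weight at least $4^{-L}$ in every position. Sample with the forms $(Pf(z))^2$, where $z$ is the vertex in a given central position and $B=\|f\|^2/d$. The set $Z'$ of chosen vertices in that position satisfies
\[
\sum_{z\in Z'}(Pf(z))^2\ge\tfrac{\alpha}{2}4^{-L}\sum_{u\notin W_0}(Pf(u))^2-o(\|f\|^2).
\]
Let $R=\{v:P(v,Z')\le\kappa_1\}$. If $f$ is supported on $R$, the left side is at most $\kappa_1\|f\|^2$. So \eqref{eq:split} applies to the rows in $R$ and the columns outside $W_0$, with $\eta$ as small as we wish once $\kappa_1$ is small.

Sample again from the bars that also avoid the first round, using the forms $\sum_{v\in R}w(v,z)f(v)^2$ and $B=\eta\|f\|^2$. Each $v\in R$ receives $w$-weight at least $\alpha4^{-L-1}-K\eta\ge\kappa_1$. We treat the three positions simultaneously.
\end{poc}

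Let $Y$ be the union of the first arms, and put $y(v)=P(v,Y)\ge\kappa_1$. Call a vertex \emph{free} if its projection lies outside $W_0$ and the bars. A \emph{connector} is a path $zaz'$ or $zabz'$ with $z,z'\in Y$ and $a,b$ free. Give it the weight
\[
\frac{P(z,a)P(a,z')}{y(a)}\qquad\text{or}\qquad\frac{P(z,a)P(a,b)P(b,z')}{\max\{y(a),y(b)\}} .
\]
The total weights at vertices and edges are $O(1)$ and $O(1/d)$, with absolute constants. So the constants $\alpha,K$ for sampling connectors do not depend on $L$.

For $F$ constant on each first arm, let $R(F)$ be the weighted sum of $(F(z)-F(z'))^2$. The walks $zaz'$ starting in a given arm have total weight at least $L/2$. Their other ends have a distribution $\nu$ with entries at most $1/(\kappa_1d)$. By Jensen's inequality, $(F(\text{arm})-\langle\nu,F\rangle)^2\le2R(F)/L$. Hence every connector satisfies
\[
(F(z)-F(z'))^2\le B:=12R(F)/L+12\|f\|^2/(\kappa_1d)+6t^2,
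\]
where $t=0$ if $G^*=G$. Sample connectors with these forms. Let $N_1$ consist of the chosen connectors and the first arms with their sockets. Since $L$ is large, a set $S'$ that splits no first arm separates the ends of at least
\begin{equation}\label{eq:connect}
\alpha R(\one_{S'})/4-o(\partial S')-O(1)
\end{equation}
chosen connectors.

We verify \ref{D3}. Let $S_Y$ be the union of the arms contained in $S$, and put $R=R(\one_{S_Y})$. At most $(L+1)e$ chosen connectors have exactly one end in $S_Y$. Let $S_1$ be the set of free vertices with at least half of their $Y$-neighbours in $S_Y$. The connectors of length three show that $S_1$ cuts $O(dR)$ edges between free vertices. By Lemma~\ref{lem:thin}(i), it extends to a set $S_2$ with $\partial S_2=O(R+1)$.

The connectors of length two show that at most $dR$ edges $za$, with $z\in Y$ and $a$ free, have $\one_{S_Y}(z)\ne\one_{S_1}(a)$. So $S_2$ and $S_Y$ disagree on at most $2(R+\partial S_2)$ vertices of $Y$. Correcting these gives a set $S'$ with $\partial S'=O(R+1)$. Now \eqref{eq:connect} yields $R=O(e+1)$. If $S'$ and $S$ disagree on a socket, then its arm is split by $S$, or its edge in $N_1$ is cut by $S$ or $S'$. By \eqref{eq:cross} there are $O(e+1)$ such sockets, and correcting them gives $\widetilde S$.

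Construct $N_2$ in the same way from the second arms, avoiding $N_1$. Every cycle uses a connector, so \ref{D4} holds.
\end{proof}

\subsection{Placing the absorbers}
\begin{lemma}\label{lem:place}
For every $\eps>0$ and integer $R\ge1$ there is $\beta>0$ such that the following holds for large $C$. Outside any $\eps_0$-thin $W_0$ there are disjoint absorbers with an $\eps$-thin union, each with $R$ \emph{reserved} ports, such that every $S\subseteq V(G)$ contains at least $\beta|S|-(\partial S+1)/\beta$ unreserved ports.
\end{lemma}
\begin{proof}
Choose $M$ large, and use thin sampling with a rate $\alpha\ll\eps/M$. It suffices to find $\Omega(s)$ unreserved ports in each set $S$ of size $s$ with $\partial S+1\le\delta s$, where $\delta$ is a small constant chosen last. For such sets $\|P\one_S-\one_S\|_1\le2\delta s$. We absorb errors $O(\delta s)+o(s)$ into the numerical constants.

Sample a set $U$ of single vertices outside $W_0$, with unit weights and the forms $(Pf(u))^2$. Then $\Theta_U\preceq O(\alpha)\cD$, $\|\one_UP\|^2\le3\alpha$ and $\alpha s/3\le|U\cap S|\le3\alpha s$. Put $y(v)=P(v,U)$. Then $\sum_Sy^2\le10\alpha^2s$. Call $v$ eligible if $v\notin V(W_0)\cup U$ and $y(v)\le100\alpha$. The sum of $y$ over the eligible vertices of $S$ is at least $\alpha s/8$.

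Sample a set $U'$ of eligible vertices at the same rate, with the forms
\[
(Pf(v))^2,\qquad y(v)(Pf(v))^2,\qquad(P\one_Uf(v))^2,\qquad\textstyle\sum_{u\in U}P(u,v)\Theta_{uv},
\]
where $\Theta_{uv}$ is the sum of $a_e$ over the two lifts of $uv$. The last form is at most $\Theta_v$. We obtain
\[
|U'\cap S|\le3\alpha s,\qquad P(U\cap S,U'\cap S)\ge\alpha^2s/21,\qquad\|\one_{U'}P\one_U\|^2\le7\alpha^2,
\]
and $\sum_{U\times U'}P(u,v)\Theta_{uv}\preceq O(\alpha^2)\cD$. Delete from $U$ the vertices with $P(u,U')>2000\alpha$. By the norm bound, we still have $P(U\cap S,U'\cap S)\ge\alpha^2s/40$.

Give each $U$--$U'$ edge weight $M/(\alpha d)$. By \eqref{eq:trace}, after discarding weight at most $1$, all these edges have $\tr_\cD\Theta_{uv}=O(M\alpha)$. Apply Lemma~\ref{lem:sample}(i) with $\Theta_{uv}$, with $(Pf(u))^2$, and with the diagonal forms that count degrees and edge multiplicities. Removing repetitions gives an $\eps$-thin bipartite graph $\Gamma$ of maximum degree $O(M)$. By \eqref{eq:cross}, it has $\Omega(M\alpha s)$ edges on its at most $6\alpha s$ vertices in $S$. The constants in these bounds are absolute.

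We extract expanders as in \cite{KS}. Put $\phi(x)=2-1/\log(3x)$. In a subgraph of average degree at least $cM$, choose $J$ maximising $\mu=e(J)/(|V(J)|\phi(|V(J)|))$. Then $\mu\ge cM/4$, and a set of $x\le|V(J)|/2$ vertices has at least $\mu x(\phi(2x)-\phi(x))$ outgoing edges. This gives \eqref{eq:profile} with $\Delta=O(M)$ and $K=O(1/c)$.

For a small absolute $c$, take a maximal disjoint family of such subgraphs of $\Gamma$. What remains has no subgraph of average degree $cM$, so the family covers $\Omega(\alpha s)$ vertices of $S$. Apply Theorem~\ref{thm:absorber} to each $J$, with constant $\beta_0$, and reserve $R$ ports. By \eqref{eq:heat}, the unreserved ports $\Pi'$ satisfy $P_J^t(\cdot,\Pi')\ge\beta_0/2$ for a constant $t$, since $M$ is large. Summing over $S\cap V(J)$ gives
\[
\beta_0|S\cap V(J)|/2\le|\Pi'\cap S|+t\,e_J(S,\overline S).
\]
Finally, sum over $J$ and use \eqref{eq:cross}.
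\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
We identify the edge $u^+v^-$ of $H$ with the arc $u\to v$. A perfect matching of $H$ is then a cover of $V(G)$ by disjoint directed cycles.

\subsection{Covering the remaining vertices by long cycles}
\begin{lemma}\label{lem:girth}
Fix $g$, and let $C$ be large. Let $W$ be a matching of $H$ whose projection is $2\eps_0$-thin. Then $H-V(W)$ has a perfect matching whose arcs contain no directed cycle of length at most $g$.
\end{lemma}
\begin{proof}
We first count cuts.

\begin{claim}
A vertex lies in at most $\exp(O(b\log^2d/d))$ connected sets $R\subseteq V(H)$ with $|R|+e(R,\overline R)\le b$.
\end{claim}
\begin{poc}
There are no such sets unless $b\ge d$. By the local lemma, $V(H)$ splits into $k=\lfloor d/(10\log d)\rfloor$ classes so that each vertex $v$ has a neighbour $z_i(v)$ in every class $i$. Record the vertices of $R$ in class $i$, and the vertices $v$ that $R$ separates from $z_i(v)$. This record determines $R$, and for some $i$ it has at most $2b/k$ entries. Together with the given vertex, the entries form a connected set in the fifth power of $H$. So there are $d^{O(b/k)}$ possibilities.
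\end{poc}

Keep each edge of $H-V(W)$ independently with probability $p=\log^3d/d$. Let $X(S)$ be the number of kept edges from $S\cap V^+$ to $V^-\setminus S$, minus its mean. For $S^*$ as in Lemma~\ref{lem:cover} and a connected set $R$, let $b(R)$ be $|R|$ plus the number of edges that meet $R$ and are cut by $R$ or $S^*$. Forbid the events
\[
|X(S^*\triangle R)-X(S^*)|>pb(R)/100,\qquad|X(S^*)|>pd(\partial S^*+1)/100,
\]
and all directed cycles of length at most $g$.

By Bernstein's inequality, the displayed events have probabilities at most $2e^{-pb(R)/10^5}$ and $2e^{-pd(\partial S^*+1)/10^5}$. They depend on at most $b(R)$ and $d\,\partial S^*$ edges. The short cycles through a given arc have total probability at most $\sum_{j=2}^gd^{j-2}p^j=o(p)$. By the claim, Lemma~\ref{lem:lll} applies with $\eps_i=p/10^6$.

For $S=S^*\triangle S'$, the difference $X(S)-X(S^*)$ is the sum of the corresponding differences over the components $R$ of $S'$. Also $\sum b(R)\le4d\,\partial S$. Thus $|X(S)|<pd(\partial S+1)/3$ for all $S$. By Lemma~\ref{lem:thin}(ii), the kept edges satisfy Hall's condition.
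\end{proof}

\subsection{Assembling the Hamilton cycle}
Apply Lemma~\ref{lem:network} in $G$ with $\eps=\eps_0/2$, obtaining $N_1,N_2,Z$ and $\kappa$. Choose $R\gg1/\kappa$ and $\eps'\ll1/R$. Lemma~\ref{lem:place} gives absorbers with an $\eps'$-thin union, and a constant $\beta$. Choose $\eps''\ll\beta,\eps'$. Apply Lemma~\ref{lem:network} in $H$ with $\eps''$, avoiding everything chosen so far, to obtain $N_1',N_2',Z'$. Finally choose $g$ large, and then $C$ large.

\medskip\noindent\textbf{Step 1: orienting the second network.}
By \ref{D3} and \eqref{eq:small}, every union of components of $N_j'$ agrees with one of four fixed sets on all but $O(1)$ sockets. Considering a random union, we see that $N_j'$ has $O(1)$ components. Add $O(1)$ virtual edges between sockets to make each $N_j'$ connected. All sockets then lie in one $2$-edge-connected component of the union. Keep only this component, orient it by Theorem~\ref{thm:classic}(iii), and delete the virtual edges. Call the resulting digraph $N$, and remove the ends of the virtual edges from $Z'$.

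Each socket now has one in-arc and one out-arc, and \ref{D2} holds with half the constant. Every $S\subseteq V(N)$ with $e$ outgoing arcs has an extension $\widetilde S\subseteq V(H)$ such that
\begin{equation}\label{eq:directed}
\widetilde S\cap Z'=S\cap Z'\qquad\text{and}\qquad\partial\widetilde S=O(e+1).
\end{equation}
Let $M_0$ be the set of edges of $N$ directed from $V^-$ to $V^+$. It has maximum degree at most two. Let $\mathcal T$ be the multiset containing the projection of each $v\in V(N)$ exactly $2-\deg_{M_0}(v)$ times. It contains every socket and, by \ref{D4}, a vertex of every cycle of $N$.

\medskip\noindent\textbf{Step 2: joining the absorbers to each other and to $N$.}
Let each port and each member of $\mathcal T$ choose $100R$ random neighbours in $Z$. A socket expects $O(R\eps'/\kappa)$ choices, and the forms $\Theta_{uv}$ of the chosen edges have expected sum $O(R\eps'/\kappa)\cD$. By \eqref{eq:trace}, each has expected trace $O(\eps'/\kappa)$. So \eqref{eq:upper} gives a choice in which these forms sum to at most $\eps_0\cD$ and no socket is chosen more than $50$ times. By Hall's theorem, we can assign $R$ private sockets to each member of $\mathcal T$ and one to each port.

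\begin{claim}
The members of $\mathcal T$ can be joined to distinct unreserved ports by internally disjoint paths through $N_1$.
\end{claim}
\begin{poc}
Edge-disjoint paths between leaves of a subcubic graph are vertex-disjoint. Let $S\subseteq V(N_1)$ cut $e$ edges. Suppose that $S$ contains all the sockets of $a$ members of $\mathcal T$, and the sockets of $b$ unreserved ports. By the max-flow min-cut theorem, it suffices to show that $a<b+e+1$.

Take $\widetilde S$ from \ref{D3}. By sparsity, at most $4\eps''|\widetilde S|$ members $v$ have $P(v,\widetilde S)\ge1/2$. For any other member counted by $a$, each of its $R$ edges $vz$ has $a_{vz}(\one_{\widetilde S})\ge1/16$ or an unsettled socket. Hence
\[
a\le4\eps''|\widetilde S|+9(\partial\widetilde S+1)/R .
\]
Lemma~\ref{lem:place} and \eqref{eq:cross} give $b\ge\beta|\widetilde S|-(9+1/\beta)(\partial\widetilde S+1)$. Since $\partial\widetilde S+1\le2(e+1)/\kappa$, the claim follows from the choice of $R$ and $\eps''$.
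\end{poc}

Add to $N_2$ one node for each absorber, joined to the sockets of its reserved ports. A cut of fewer than $10$ edges between two nodes would have at least $R-10$ sockets on each side. This contradicts \ref{D3} and \eqref{eq:small}. By Theorem~\ref{thm:classic}(ii), there are disjoint paths through $N_2$, between reserved ports, that connect all the absorbers.

Cover each absorber by disjoint paths that pair up its ports. Together with $M_0$ and the paths just found, they form a $2\eps_0$-thin subgraph of $G$. All its degrees are two, except at unused ports, where they are one. Orient its paths and cycles to obtain a matching $W$ of $H$. Let $F$ be the matching given by Lemma~\ref{lem:girth}. Call a directed cycle \emph{free} if all its arcs lie in $F$.

\medskip\noindent\textbf{Step 3: opening the free cycles.}
For a function $f$ on $V(H)$, let $\bar f(v)$ be its average over the neighbours of $v$ in $Z'$. For $e=u^+v^-\in F$ put $q_e(f)=(\bar f(u^+)-\bar f(v^-))^2$, and let $B=\cD+\sum_Fq_e$. By \eqref{eq:trace}, at least half of the arcs of each free cycle have $\tr_Bq_e\le3/g$. Choosing among these at random and using \eqref{eq:upper}, we find a set $F_0$ with one arc of each free cycle such that
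\begin{equation}\label{eq:cutarcs}
\textstyle\sum_{F_0}q_e\preceq64B/g .
\end{equation}

Form a flow network on $V(N)\cup V(F)$, giving the arcs of $N$ capacity one. For each $u^+v^-\in F$, add arcs of infinite capacity from $u^+$ to its neighbours in $Z'$, and to $v^-$ from its neighbours in $Z'$. If $u^+v^-\in F_0$, give $u^+$ supply one and $v^-$ demand one. Otherwise, add an arc of capacity one from $v^-$ to $u^+$.

\begin{claim}
There is an integral flow that meets all supplies and demands.
\end{claim}
\begin{poc}
Let $S$ be a set of nodes that is left by no infinite arc and by $e$ arcs of $N$. Let $a$ count the arcs of $F_0$ with $u^+\in S$ and $v^-\notin S$. Let $b$ count the arcs of $F$ with $u^+\notin S$ and $v^-\in S$. We need $a<b+x$, where $x=e+1$.

Let $f$ be the indicator of the set $\widetilde S$ from \eqref{eq:directed}. By \ref{D2}, $\|\bar f-f\|_1=O(x)$. If $u^+\in S$ then $\bar f(u^+)=1$, and if $v^-\notin S$ then $\bar f(v^-)=0$. Hence $a\le\sum_{F_0}q_e(f)$, and at most $b+O(x)$ arcs of $F$ have $(f(u^+),f(v^-))=(0,1)$.

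In the perfect matching $F\cup W$, the numbers of arcs of types $(1,0)$ and $(0,1)$ differ by $|\widetilde S\cap V^+|-|\widetilde S\cap V^-|\le\partial\widetilde S$. By \eqref{eq:cross}, only $O(x)$ arcs of $W$ are cut. Therefore $\sum_Fq_e(f)\le2b+O(x)$. Now \eqref{eq:cutarcs} gives $a=O((b+x)/g)<b+x$.
\end{poc}

Start from the $2$-regular multigraph on $V(G)$ given by $F\cup W$. Delete $F_0$ and the edges that carry flow from $V^-$ to $V^+$. Add the edges that carry flow from $V^+$ to $V^-$. Conservation of flow preserves all degrees, and the paths of Step~2 are untouched.

Every cycle now meets an absorber. Indeed, a cycle that meets $N$ either lies within $N$ or leaves it at a member of $\mathcal T$. In both cases it contains a member of $\mathcal T$, and hence a port. A cycle that avoids $N$ is an unchanged cycle of $F\cup W$ and is not free, so it too contains a port.

\medskip\noindent\textbf{Step 4: merging.}
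Consider the absorbers in turn. After the paths inside an absorber $A$ are removed, the remainder of the cycles through $A$ pairs up its ports. By the definition of an absorber, we can choose new paths inside $A$ that turn all these cycles into one cycle with the same vertices. This operation only merges cycles. At the end, each absorber lies on a single cycle. The paths through $N_2$ show that it is the same cycle for all absorbers, so it is a Hamilton cycle of $G$. \qed

\section{Concluding remarks}\label{sec:conc}
Together with \cite{CLWY}, Theorem~\ref{thm:main} shows that the guaranteed circumference of a regular $\gamma$-edge-expander rises from $O(\gamma n)$ to $n$ while the degree changes by only a constant factor. The consequences for the other notions of expansion follow quickly.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Part (i) follows from Cheeger's inequality $h(G)\ge(d-\lambda_2)/2$. By \cite[Proposition~5.1]{CLWY}, the graph in (ii) is an $(s/d)$-edge-expander, and the graph in (iii) is a $\gamma$-edge-expander with $\gamma=\eps_1/(2\log^2\frac{15n}{2k})$.
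\end{proof}

\subsection{Limitations of the method and further questions}
Our constant $C$ is enormous, and the proof gives no efficient algorithm, since it relies on Theorem~\ref{thm:mss}.

\begin{problem}
What is the infimum of the constants $C$ for which Theorem~\ref{thm:main} holds?
\end{problem}

Corollary~\ref{cor:main}(iii) excludes the examples sought in \cite[Problem~5.4]{CLWY} when $d$ is a large multiple of $\log^2n$, but it does not cover robust expanders of constant degree. Theorem~\ref{thm:absorber} needs only sublinear expansion. Linear expansion enters through the form $\cD$ and the count of cuts in Lemma~\ref{lem:girth}. It may be that large sets need no growth at all.

\begin{problem}
Is there a constant $C$ such that every $n$-vertex $d$-regular graph with $e(X,\overline X)\ge C\min\{|X|,d\}$ for all $|X|\le n/2$ is Hamiltonian?
\end{problem}

\medskip\noindent\textbf{Declaration of AI use.} This manuscript, including its proofs, was produced by an AI model.

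\begingroup\footnotesize
\begin{thebibliography}{99}
\bibitem{AO} N. Anari and S. Oveis Gharan, Effective-resistance-reducing flows, spectrally thin trees, and asymmetric TSP, \emph{Proc. FOCS} (2015).
\bibitem{BL} Y. Bilu and N. Linial, Lifts, discrepancy and nearly optimal spectral gap, \emph{Combinatorica} 26 (2006), 495--519.
\bibitem{Bow} M. Bownik, Selector form of Weaver's conjecture and frame sparsification, arXiv:2405.18235.
\bibitem{BJ} D. Brada\v{c} and O. Janzer, Hamiltonicity of regular sublinear expanders, arXiv:2605.15043.
\bibitem{CLWY} Y. Chen, H. Liu, X. Wei and F. Yang, Small circumference in regular sublinear expanders, arXiv:2608.20190.
\bibitem{Dirac} G. A. Dirac, Some theorems on abstract graphs, \emph{Proc. London Math. Soc.} 2 (1952), 69--81.
\bibitem{DMMPS} N. Dragani\'c, R. Montgomery, D. Munh\'a Correia, A. Pokrovskiy and B. Sudakov, Hamiltonicity of expanders: optimal bounds and applications, arXiv:2402.06603.
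\bibitem{HO} N. J. A. Harvey and N. Olver, Pipage rounding, pessimistic estimators and matrix concentration, \emph{Proc. SODA} (2014).
\bibitem{HMMP} J. Hyde, N. Morrison, A. M\"uyesser and M. Pavez-Sign\'e, Spanning trees in pseudorandom graphs via sorting networks, arXiv:2311.03185.
\bibitem{KS} J. Koml\'os and E. Szemer\'edi, Topological cliques in graphs II, \emph{Combin. Probab. Comput.} 5 (1996), 79--90.
\bibitem{KrS} M. Krivelevich and B. Sudakov, Sparse pseudo-random graphs are Hamiltonian, \emph{J. Graph Theory} 42 (2003), 17--33.
\bibitem{LMS} S. Letzter, A. Methuku and B. Sudakov, Nearly Hamilton cycles in sublinear expanders, and applications, \emph{J. London Math. Soc.} (2026).
\bibitem{LT} C. Li and Y. Tang, Hamiltonicity of regular vertex expanders at every density, arXiv:2608.26718.
\bibitem{MSS} A. W. Marcus, D. A. Spielman and N. Srivastava, Interlacing families II: mixed characteristic polynomials and the Kadison--Singer problem, \emph{Ann. of Math.} 182 (2015), 327--350.
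\bibitem{Mont} R. Montgomery, Recent progress in graph theory using expansion, arXiv:2607.26049.
\bibitem{MP} B. Morris and Y. Peres, Evolving sets, mixing and heat kernel bounds, \emph{Probab. Theory Related Fields} 133 (2005), 245--266.
\bibitem{Muy} A. M\"uyesser, Hamiltonicity of mildly pseudorandom regular graphs, arXiv:2609.35766.
\bibitem{PRS} L. Pyber, V. R\"odl and E. Szemer\'edi, Dense graphs without 3-regular subgraphs, \emph{J. Combin. Theory Ser. B} 63 (1995), 41--54.
\bibitem{RRS} V. R\"odl, A. Ruci\'nski and E. Szemer\'edi, A Dirac-type theorem for 3-uniform hypergraphs, \emph{Combin. Probab. Comput.} 15 (2006), 229--251.
\bibitem{Sey} P. D. Seymour, Nowhere-zero 6-flows, \emph{J. Combin. Theory Ser. B} 30 (1981), 130--135.
\bibitem{WW} D. B. West and H. Wu, Packing of Steiner trees and $S$-connectors in graphs, \emph{J. Combin. Theory Ser. B} 102 (2012), 186--205.
\end{thebibliography}
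\endgroup

\end{document}
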